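\documentclass[10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate,hyperref}

\newcommand{\set}[2]{\{ #1 \mid #2 \}}
\newcommand{\seq}[1]{\langle #1 \rangle}
\newcommand{\assign}{\mathrel{:=}}
\newcommand{\cont}{\mathfrak{c}}
\newcommand{\rest}{\mathbin{\upharpoonright}}
\newcommand{\cat}{{}^{\frown}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\dom}{dom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\title{Normal Moore spaces and the size of the continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Call an upward closed family of sets an $\aleph_0$-filter if it is closed under intersections of decreasing $\omega_1$-sequences. This is the countable counterpart of P\v{r}enosil's notion of an $n$-filter. We use $\aleph_0$-filters to construct a normal metacompact Moore space which is not metrizable, assuming only that no weakly Mahlo cardinal is less than or equal to $2^{\aleph_0}$. In particular, the normal Moore space conjecture is inconsistent with $2^{\aleph_0} = \aleph_2$. This answers a question of Tall and extends Fleissner's theorem that the conjecture fails under the Continuum Hypothesis.
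\end{abstract}

\maketitle

\section{Introduction}

  Two theorems frame what is known about the conjecture of Jones~\cite{jones} that every normal Moore space is metrizable. Nyikos~\cite{nyikos} derived the conjecture from the Product Measure Extension Axiom, which Kunen had proved consistent relative to a strongly compact cardinal. Fleissner~\cite{fleissner1,fleissner2} refuted it under the Continuum Hypothesis, and also under the assumption that there is no inner model with a measurable cardinal. The first theorem makes the continuum $\cont \assign 2^{\aleph_0}$ enormous, while the second only shows that it must exceed $\aleph_1$.

  Can the conjecture hold when the continuum is small, say when $\cont = \aleph_2$? This question was asked by Tall~\cite{tall90} (see also~\cite{watson}). We show that it cannot:
\begin{center}
  \emph{if every normal Moore space is metrizable,\\ then some cardinal $\nu \leq \cont$ is weakly Mahlo.}
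\end{center}
  Our counterexample is a single space, defined in ZFC, which is always a normal metacompact Moore space. The assumption on $\cont$ is needed only to prove that it is not collectionwise normal (Theorem~\ref{thm: main}).

  The tool that we use has an analogue in lattice theory. P\v{r}enosil~\cite{prenosil} calls an upward closed subset of a distributive lattice an \emph{$n$-filter} if it contains the meet of $n+1$ elements whenever it contains the meet of every $n$ of them. He describes the $n$-filter generated by a set, and shows that a prime $n$-filter splits into at most $n$ prime filters. Thus an upward closed set with a weak intersection property can still be analyzed in terms of ultrafilters. We prove similar results with $\aleph_0$ and $\aleph_1$ in place of $n$ and $n+1$. Call a family of subsets of $X$ \emph{tight} if for each $f\colon X \to \omega$ it contains some set $\set{x}{f(x) < m}$. If no weakly Mahlo cardinal is at most $\cont$ and no measurable cardinal is at most $|X|$, we find that
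\begin{center}
  \emph{each tight $\aleph_0$-filter on $X$ contains a finite set.}
\end{center}

  The central step is to turn this into a statement which does not mention $\aleph_0$-filters. Suppose that for each $f\colon X \to \omega$ we are given one of the sets $\set{x}{f(x) < m}$, called the \emph{window} of $f$, and a $2$-colouring of this set. Under the same assumptions,
\begin{center}
  \emph{two windows with the same $m$ have a finite intersection\\ on which their colourings agree}
\end{center}
  (Theorem~\ref{thm: windows}). In the application, $X$ is the set of tasks which a space has to perform in order to be normal, and a window is the set of tasks performed by a basic neighbourhood. Compatible windows then give neighbourhoods which meet.

  Besides Fleissner's hypotheses, counterexamples to the conjecture have been obtained from Martin's Axiom with $\cont > \aleph_1$ (see~\cite{tall77}). In the other direction, Dow, Tall and Weiss~\cite{dtw} showed that the conjecture holds after adding supercompact many Cohen reals. The continuum is weakly Mahlo in their model, as it is under the axiom used by Nyikos. We know of no earlier result which refutes the conjecture from an upper bound on $\cont$ other than $\cont = \aleph_1$.

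  Several of our ingredients are classical. The space follows the pattern of those of Navy~\cite{navy} and Fleissner~\cite{fleissner2}: a metrizable space of sequences is enlarged by isolated points which tie pairs of finite sequences together. Comparing interlaced sequences of countable ordinals is also a feature of their arguments. Section~\ref{sec: partitions} adapts methods of Ulam~\cite{ulam}, Tarski~\cite{tarski} and Hajnal~\cite{hajnal}, and is close in spirit to Mazur's theorem on sequentially continuous maps~\cite{mazur}. Section~\ref{sec: windows} uses the function $\rho$ of Todorcevic~\cite{todorcevic87}. The reader is assumed to know the $\Delta$-system lemma, Fodor's lemma and countable elementary submodels.

\section{Basic properties of \texorpdfstring{$\aleph_0$}{aleph-0}-filters}

  We work in ZFC. An \emph{upset} on a set $X$ is a family of subsets of $X$ closed under supersets.

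\subsection{Defining \texorpdfstring{$\aleph_0$}{aleph-0}-filters}

  An upset $\K$ is an \emph{$\aleph_0$-filter} if for all sets $A_\gamma \subseteq X$ with $\gamma < \omega_1$
\begin{align*}
  \bigcap_{\gamma \in \Gamma} A_\gamma \in \K \text{ for each non-empty countable } \Gamma \subseteq \omega_1 \implies \bigcap_{\gamma < \omega_1} A_\gamma \in \K.
\end{align*}
  Like an $n$-filter, it need not be closed under binary intersections. An indexed family of sets is \emph{point-countable} if each point belongs to only countably many of its terms.

\begin{fact} \label{fact: definitions}
  The following are equivalent for each upset $\K$:
\begin{enumerate}[(i)]
  \item $\K$ is an $\aleph_0$-filter,
  \item $\K$ is closed under intersections of decreasing $\omega_1$-sequences,
  \item if $\seq{B_\gamma \mid \gamma < \omega_1}$ is point-countable and $A \cup B_\gamma \in \K$ for all $\gamma$, then $A \in \K$.
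\end{enumerate}
\end{fact}

\begin{proof}
  (i) $\Rightarrow$ (ii): the intersection of countably many terms of a decreasing $\omega_1$-sequence includes a later term. (ii) $\Rightarrow$ (iii): the sets $A \cup \bigcup_{\beta \geq \gamma} B_\beta$ decrease to~$A$. (iii) $\Rightarrow$ (i): take $A \assign \bigcap_{\gamma} A_\gamma$ and $B_\gamma \assign \bigcap_{\beta \leq \gamma} A_\beta \setminus A$.
\end{proof}

\subsection{Generating \texorpdfstring{$\aleph_0$}{aleph-0}-filters}

  Given an upset $\U$, let $\U^{(0)} \assign \U$, and let $\U^{(r+1)}$ consist of the intersections of decreasing $\omega_1$-sequences in $\U^{(r)}$. Each $\U^{(r)}$ is an upset.

\begin{lemma}[Generating $\aleph_0$-filters] \label{lemma: generating}
  Let $\U_i$ for $i \in I$ be a countable family of upsets. The smallest $\aleph_0$-filter which includes each $\U_i$ is $\bigcup_{i \in I} \bigcup_{r < \omega} \U_i^{(r)}$.
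\end{lemma}

\begin{proof}
  Each $\aleph_0$-filter which includes the $\U_i$ includes this union. Conversely, a decreasing $\omega_1$-sequence in the union has a cofinal subsequence in a single $\U_i^{(r)}$, so its intersection lies in $\U_i^{(r+1)}$.
\end{proof}

  A member of $\U^{(r)}$ can be enlarged to a member of $\U$ in a controlled way.

\begin{lemma} \label{lemma: enlarging}
  Let $F \in \U^{(r)}$. Then there is $\varphi\colon X \times \omega_1 \to \omega_1$ such that for all countable ordinals $a_0 < b_0 < \dots < a_{r-1} < b_{r-1}$
\begin{align*}
  F \cup \set{x \in X}{\varphi(x, a_i) > b_i \text{ for some } i < r} \in \U.
\end{align*}
\end{lemma}

\begin{proof}
  Unravelling the definition gives sets $A_\tau$, indexed by the sequences $\tau$ of countable ordinals of length at most $r$, such that $A_{\emptyset} = F$, such that $A_\tau \in \U$ if $|\tau| = r$, and such that the sets $A_{\tau \cat \gamma}$ decrease to $A_\tau$ if $|\tau| < r$. Let $\varphi(x, a)$ be the least $\gamma$ such that $x \notin A_{\tau \cat \gamma} \setminus A_\tau$ for each of the countably many $\tau$ of length less than $r$ whose entries are at most $a$.

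  Take $\tau \assign \seq{b_0, \dots, b_{r-1}}$. If $x \in A_\tau \setminus F$, then $x \in A_{\tau \rest (i+1)} \setminus A_{\tau \rest i}$ for some $i < r$. The entries of $\tau \rest i$ are below $a_i$, so $\varphi(x, a_i) > b_i$. The displayed set thus includes~$A_\tau$.
\end{proof}

\section{\texorpdfstring{$\aleph_0$}{aleph-0}-filters and partitions} \label{sec: partitions}

  Recall that an upset $\U$ on $X$ is \emph{tight} if for each $f\colon X \to \omega$ there is $m < \omega$ with $\set{x}{f(x) < m} \in \U$. We call $X$ \emph{thin} if each tight $\aleph_0$-filter on $X$ contains a finite set. Our aim in this section is to show that many sets are thin.

  A partition of $X$ is \emph{free} for $\U$ if no union of finitely many of its cells, including the empty union, lies in $\U$. Thus $\U$ is tight if and only if no countable partition is free for it.

\subsection{Merging the cells of a free partition}

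  A regular uncountable cardinal is \emph{weakly Mahlo} if the regular cardinals below it form a stationary set. The next lemma is a version of Hajnal's Ulam matrices~\cite{hajnal}. We prove it using walks on ordinals, as in~\cite{todorcevic07}.

\begin{lemma} \label{lemma: matrix}
  Let $\nu$ be a regular uncountable cardinal which is not weakly Mahlo. Then there are a club $C \subseteq \nu$ of limit ordinals and, for each $\xi < \nu$, an injective function $u_\xi$ on $C \cap (\xi+1)$ such that $u_\xi(\alpha)$ is a finite sequence of ordinals below $\alpha$.
\end{lemma}

\begin{proof}
  Let $C$ be a club of non-zero limit ordinals which contains no regular cardinal. For $0 < \xi < \nu$ choose a cofinal set $K_\xi \subseteq \xi$ as follows. If $\xi = \eta + 1$, let $K_\xi \assign \{ \eta \}$. If $\xi$ is a singular limit ordinal, let $K_\xi$ have order type $\cf \xi$ and minimum above $\cf \xi$. If $\xi$ is an infinite regular cardinal, then $C \cap \xi$ is bounded in $\xi$, and we let $K_\xi$ lie above it. In each case $\otp(K_\xi \cap \alpha) < \alpha$ for all $\alpha \in C \cap \xi$.

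  Define $u_\xi$ by recursion on $\xi$. If $\xi \in C$, let $u_\xi(\xi)$ be the empty sequence. For $\alpha \in C \cap \xi$ let
\begin{align*}
  u_\xi(\alpha) \assign \seq{\otp(K_\xi \cap \alpha)} \cat u_\eta(\alpha), \text{ where } \eta \assign \min (K_\xi \setminus \alpha).
\end{align*}
  The first entry of $u_\xi(\alpha)$ determines $\eta$, so $u_\xi$ is injective by induction.
\end{proof}

\begin{lemma}[Merging cells] \label{lemma: merging}
  Let $\PP$ be a partition which is free for an $\aleph_0$-filter~$\K$. Let $\QQ \subseteq \PP$, and suppose that no weakly Mahlo cardinal is at most $|\QQ|$. Then the cells of $\QQ$ can be merged into countably many cells so that the resulting partition is still free for $\K$.
\end{lemma}

\begin{proof}
  We use induction on $\nu \assign |\QQ|$. For countable $\nu$ there is nothing to do.

  If $\nu$ is singular, split $\QQ$ into $\cf \nu$ groups of size less than $\nu$, and apply the inductive hypothesis to one group after another. Freeness survives limit stages, because any finitely many cells of the limit partition occur together at an earlier stage. In the end $\QQ$ has been merged into at most $\cf \nu$ cells, and the inductive hypothesis applies once more.

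  If $\nu$ is regular and uncountable, enumerate $\QQ$ injectively as $\seq{Q_\xi \mid \xi < \nu}$ and take $C$ and $u_\xi$ from Lemma~\ref{lemma: matrix}. For $\alpha \in C$ and $w \in \alpha^{<\omega}$ let
\begin{align*}
  B_{\alpha, w} \assign \bigcup \set{Q_\xi}{\alpha \leq \xi < \nu \text{ and } u_\xi(\alpha) = w}.
\end{align*}
  For fixed $w$ these sets are pairwise disjoint, since each $u_\xi$ is injective. Let $\PP_\alpha$ be obtained from $\PP$ by replacing the cells $Q_\xi$ for $\xi \geq \alpha$ by the non-empty sets $B_{\alpha, w}$. This merges $\QQ$ into fewer than $\nu$ cells. By the inductive hypothesis it suffices to show that some $\PP_\alpha$ is free.

  Otherwise, for each $\alpha \in C$ there are finite sets $S_\alpha \subseteq \PP$ and $J_\alpha \subseteq \alpha^{<\omega}$ with $\bigcup S_\alpha \cup \bigcup_{w \in J_\alpha} B_{\alpha, w} \in \K$. The ordinals which occur in $J_\alpha$ are bounded below $\alpha$. By Fodor's lemma and the regularity of $\nu$, the set $J_\alpha$ takes a constant value $J$ for $\nu$ many $\alpha$. Among these choose $\aleph_1$ many for which the sets $S_\alpha$ form a $\Delta$-system, with root $S$. For these $\alpha$, each point lies in at most $|J| + 1$ of the sets
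\begin{align*}
  \bigcup (S_\alpha \setminus S) \cup \bigcup_{w \in J} B_{\alpha, w}.
\end{align*}
  Fact~\ref{fact: definitions} yields $\bigcup S \in \K$, which contradicts the freeness of $\PP$.
\end{proof}

\begin{theorem} \label{thm: small sets}
  If no weakly Mahlo cardinal is at most $|X|$, then $X$ is thin.
\end{theorem}

\begin{proof}
  If an $\aleph_0$-filter on $X$ contains no finite set, then the partition into singletons is free for it. By Lemma~\ref{lemma: merging} so is some countable partition.
\end{proof}

\subsection{Prime \texorpdfstring{$\aleph_0$}{aleph-0}-filters as unions of ultrafilters}

  We shall need a thin set of size $\beth_\omega$, and our assumption on $\cont$ does not exclude weakly Mahlo cardinals between $\cont$ and $\beth_\omega$. To pass them we use an infinite version of the decomposition of prime $n$-filters in~\cite[Section~3.1]{prenosil}. Its main implication is a classical argument of Ulam and Tarski~\cite{ulam,tarski}.

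  An upset $\V$ is \emph{$\cont$-prime} if no union of at most $\cont$ sets outside $\V$ lies in $\V$. In particular, $\emptyset \notin \V$.

\begin{theorem}[Prime $\aleph_0$-filters] \label{thm: prime}
  The following are equivalent for each $\cont$-prime upset $\V$:
\begin{enumerate}[(i)]
  \item $\V$ is an $\aleph_0$-filter,
  \item each pairwise disjoint subfamily of $\V$ is countable,
  \item $\V$ is a union of countably many $\cont^{+}$-complete ultrafilters.
\end{enumerate}
\end{theorem}

\begin{proof}
  (i) $\Rightarrow$ (ii): use Fact~\ref{fact: definitions}(iii) with $A \assign \emptyset$. (iii) $\Rightarrow$ (i): a decreasing $\omega_1$-sequence in $\V$ has a cofinal subsequence in one of the ultrafilters.

  (ii) $\Rightarrow$ (iii): call a member of $\V$ an atom if it is not the union of two disjoint members. Suppose that some $B \in \V$ includes no atom. Split $B$ into two disjoint members of $\V$, split each of these again, and continue transfinitely, taking intersections along branches at limit stages. A branch stops when its set is no longer in $\V$. The branch followed by a point of $B$ stops at a countable stage, since otherwise the halves which it leaves behind contradict (ii). Hence $B$ is a union of at most $|2^{<\omega_1}| = \cont$ sets outside $\V$, which is impossible.

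  Now take a maximal disjoint family of atoms. It is countable, and the complement of its union is not in $\V$ by the previous paragraph. Therefore $\V$ is the union of the families $\set{A \subseteq X}{A \cap B \in \V}$, where $B$ ranges over these atoms. Each such family is a $\cont$-prime upset containing exactly one of any two complementary sets, so it is a $\cont^{+}$-complete ultrafilter.
\end{proof}

\begin{theorem}[Thin sets] \label{thm: thin}
  Suppose that $\cont$ is thin and that each countably complete ultrafilter on $X$ is principal. Then $X$ is thin.
\end{theorem}

\begin{proof}
  Let $\K$ be a tight $\aleph_0$-filter on $X$. We may assume that $\emptyset \notin \K$. Call a partition of $X$ small if it has at most $\cont$ cells. Countably many small partitions have a small common refinement.

  No small partition is free for $\K$. Indeed, let $h\colon X \to \cont$ be a map whose non-empty fibres are the cells. Then $\set{J \subseteq \cont}{h^{-1}[J] \in \K}$ is a tight $\aleph_0$-filter on $\cont$, so it contains a finite set.

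  It follows that for some $n < \omega$ each small partition has at most $n$ cells whose union lies in $\K$. Otherwise we could choose a counterexample for each $n$, and their common refinement would be free. Take the least such $n$. Then $n \geq 1$, and there is a small partition $\PP$ in which no union of fewer than $n$ cells lies in $\K$. Call a small partition \emph{fine} if it refines $\PP$. A \emph{core} of a fine partition is a set of $n$ of its cells whose union lies in $\K$.

  Each fine partition $\QQ$ has a core, and no union of fewer than $n$ of its cells lies in~$\K$. It has only countably many cores: otherwise uncountably many of them would form a $\Delta$-system, and by Fact~\ref{fact: definitions} the union of the root would lie in $\K$. Let $Z(\QQ)$ be the union of all cells which occur in cores of $\QQ$, so that $Z(\QQ)$ is a union of countably many cells. If $\QQ'$ is a small refinement of $\QQ$, then the cells of $\QQ$ which include the cells of a core of $\QQ'$ form a core of $\QQ$. Hence $Z(\QQ') \subseteq Z(\QQ)$. Define
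\begin{align*}
  \V \assign \set{B \subseteq X}{B \cap Z(\QQ) \neq \emptyset \text{ for each fine } \QQ}.
\end{align*}
  Taking common refinements shows that the sets outside $\V$ are closed under countable unions.

  Consider at most $\cont$ pairwise disjoint sets $B_\xi$, and a fine $\QQ$ such that each $B_\xi$ is a union of cells. Then $Z(\QQ)$ meets only countably many $B_\xi$, so the union of all the others is not in $\V$. This shows both that $\V$ is $\cont$-prime and that it satisfies condition (ii) of Theorem~\ref{thm: prime}. Therefore $\V$ is a union of countably many countably complete ultrafilters, and these are principal. Let $E$ be the countable set of points which generate them. Since $X \setminus E \notin \V$, there is a fine $\QQ$ with $Z(\QQ) \subseteq E$. Refine $\QQ$ so that each point of $E$ becomes a cell. A core of this refinement consists of singletons, so $\K$ contains a finite set.
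\end{proof}

  The least size of a set with a non-principal countably complete ultrafilter is a measurable cardinal, and therefore exceeds $\beth_\omega$. We obtain the following.

\begin{corollary} \label{cor: beth}
  If $\cont$ is thin, then so is each set of size at most $\beth_\omega$. This is the case if no weakly Mahlo cardinal is at most $\cont$.
\end{corollary}

\section{Windows} \label{sec: windows}

  This section is devoted to the proof of the following theorem.

\begin{theorem}[Window theorem] \label{thm: windows}
  Let $X$ be thin. Suppose that each $f\colon X \to \omega$ is assigned a number $m(f) < \omega$ and a function $p_f\colon W(f) \to 2$, where
\begin{align*}
  W(f) \assign \set{x \in X}{f(x) < m(f)}.
\end{align*}
  Then there are $f$ and $g$, not necessarily distinct, such that $m(f) = m(g)$, the set $W(f) \cap W(g)$ is finite, and $p_f$ and $p_g$ agree on this set.
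\end{theorem}

  By thinness, there are windows which consist of a finite set together with points of the kind described in Lemma~\ref{lemma: enlarging}. We build a function which takes large values at such points, so that its own window misses them. We do not know in advance which number will be assigned to this function, so we must do this for all numbers at once. The difficulty is that the points dealt with on behalf of one number re-enter the window for larger numbers. We therefore arrange the values at these points so that they contribute disjoint sets to the two windows being compared.

  Fix $X$ and the assignment for the rest of the section.

\subsection{Catching points}

  By a theorem of Todorcevic~\cite{todorcevic87} (see also~\cite[Chapter~3]{todorcevic07}), there is a function $\rho\colon [\omega_1]^2 \to \omega$ such that for all $\alpha < \beta < \gamma < \omega_1$ and $k < \omega$
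\begin{align}
  & \set{\xi < \gamma}{\rho(\xi, \gamma) < k} \text{ is finite,} \label{eq: finite} \\
  & \rho(\alpha, \gamma) \leq \max \{ \rho(\alpha, \beta), \rho(\beta, \gamma) \}, \qquad \rho(\alpha, \beta) \leq \max \{ \rho(\alpha, \gamma), \rho(\beta, \gamma) \}. \notag
\end{align}
  We treat $\rho$ as a symmetric function with $\rho(\alpha, \alpha) = 0$. The two inequalities then give, for all countable ordinals $u$, $v$ and $\delta$,
\begin{align}
  u \leq \delta \implies \rho(u, v) \leq \max \{ \rho(u, \delta), \rho(\delta, v) \}. \label{eq: triangle}
\end{align}

  Let $\chi$ be a sufficiently large regular cardinal. Let $N_0 \in N_1 \in \dots$ be countable elementary submodels of $H(\chi)$ such that $N_0$ contains $X$, $\rho$ and the assignment. For $j < \omega$, $x \in X$ and $a < \omega_1$, let $\delta_j(x, a)$ be the least ordinal $\delta > a$ such that $\varphi(x, \beta) < \delta$ for all $\beta < \delta$ and all functions $\varphi\colon X \times \omega_1 \to \omega_1$ in $N_j$. This ordinal is countable, the function $\delta_j$ belongs to $N_{j+1}$, and
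\begin{align}
  & a \leq e < \delta_j(x, a) \implies \delta_j(x, e) = \delta_j(x, a), \label{eq: gap} \\
  & \varphi(x, a) < \delta_j(x, a) \text{ for each } \varphi\colon X \times \omega_1 \to \omega_1 \text{ in } N_j. \label{eq: bound}
\end{align}

  An \emph{index of length $m \leq \omega$} is a strictly increasing sequence of countable ordinals
\begin{align*}
  s = \seq{a_0, e_0, b_0, a_1, e_1, b_1, \dots}
\end{align*}
  consisting of $m$ triples. We say that $s$ \emph{catches $x$ at level $j < m$} if $\delta_j(x, a_j) > b_j$. Let $D(s)$ be the set of points which $s$ catches at some level. If $j$ is the first level at which $s$ catches $x$, let
\begin{align*}
  h_s(x) \assign \max \big( \{ j \} \cup \set{\rho(\delta_i(x, e_i), b_i)}{i \leq j} \big).
\end{align*}
  For finite $m$ let $V(s) \assign \set{x \in D(s)}{h_s(x) < m}$. If $\sigma$ is an index of length $\omega$ and $\sigma_m$ consists of its first $m$ triples, then
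\begin{align}
  \set{x \in D(\sigma)}{h_\sigma(x) < m} = V(\sigma_m). \label{eq: initial}
\end{align}

  Below, the entries of an index $s'$ are denoted $a'_j$, $e'_j$, $b'_j$. Indices $s$ and $s'$ of finite lengths $m$ and $m'$ are \emph{apart} if for each $j < \min \{ m, m' \}$
\begin{align*}
  & a_j < e'_j < b_j, & & a'_j < e_j < b'_j, & & \rho(b_j, b'_j) \geq \max \{ m, m' \}.
\end{align*}

\begin{lemma} \label{lemma: apart}
  Let $s$ and $s'$ be indices of finite lengths $m$ and $m'$.
\begin{enumerate}[(i)]
  \item If $m = m'$ and $a_j < a'_j < b'_j < b_j$ for each $j < m$, then $D(s) \subseteq D(s')$.
  \item If $s$ and $s'$ are apart, then $V(s) \cap V(s') = \emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
  (i): if $\delta_j(x, a_j) > b_j$, then $\delta_j(x, a'_j) = \delta_j(x, a_j) > b'_j$ by~\eqref{eq: gap}.

  (ii): suppose that $x \in V(s) \cap V(s')$. Let $j$ and $j'$ be the first levels at which $s$ and $s'$ catch $x$. By symmetry we may assume that $j \leq j'$. Let $\delta \assign \delta_j(x, a_j) > b_j$. Both $e_j$ and $e'_j$ lie between $a_j$ and $b_j$, so $\delta_j(x, e_j) = \delta_j(x, e'_j) = \delta$ by~\eqref{eq: gap}. Hence $\rho(\delta, b_j) \leq h_s(x) < m$ and $\rho(\delta, b'_j) \leq h_{s'}(x) < m'$. Now~\eqref{eq: triangle} gives $\rho(b_j, b'_j) < \max \{ m, m' \}$, a contradiction.
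\end{proof}

\subsection{Recording windows}

  Let $E \assign X \cap \bigcup_j N_j$. Write this countable set as an increasing union of finite sets $E_m \subseteq N_m$. Given an index $s$ of finite length $m$ and a function $q\colon E_m \to 2$, let $\U(s, q)$ be the upset of all $A \subseteq X$ for which there is $g\colon X \to \omega$ such that
\begin{align}
  & m(g) = m, & & p_g \text{ agrees with } q \text{ on } E_m \cap W(g), & & W(g) \subseteq V(s) \cup (A \setminus D(s)). \label{eq: witness}
\end{align}
  For $r < \omega$ let $S(m, q, r)$ be the set of indices $s$ of length $m$ such that $\U(s, q)^{(r)}$ contains a finite set. Since $q$ and $\delta_0, \dots, \delta_{m-1}$ belong to $N_m$, so do the map $s \mapsto \U(s, q)$ and the set $S(m, q, r)$.

  Let $S$ be a set of indices of length $m$. A \emph{tree for $S$} is a non-empty set $T$ of sequences with at most $3m$ entries, closed under initial segments, in which each sequence with fewer than $3m$ entries has uncountably many immediate successors and each sequence with $3m$ entries (each \emph{leaf}) lies in $S$. We call $(m, q, r)$ a \emph{task} if there is a tree for $S(m, q, r)$. There are only countably many tasks.

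\begin{lemma} \label{lemma: tasks}
  For each task $(m, q, r)$ there are, in $N_m$, a tree $T$ for $S(m, q, r)$ and a family of finite sets $F(t) \subseteq X$ for $t \in T$ such that:
\begin{enumerate}[(i)]
  \item if $t \in T$ is not a leaf, then the sets $F(t \cat \gamma)$ for $t \cat \gamma \in T$ include $F(t)$, and the differences $F(t \cat \gamma) \setminus F(t)$ are pairwise disjoint,
  \item $F(\emptyset) \subseteq E$,
  \item if $s$ is a leaf of $T$ and $\sigma$ is an index of length $\omega$ whose entry $a_m$ exceeds all entries of $s$, then $F(s) \cup D(\sigma) \in \U(s, q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
  Take a tree for $S(m, q, r)$. For each leaf $s$ choose a finite set $F(s) \in \U(s, q)^{(r)}$ and a function $\varphi_s$ for this set as in Lemma~\ref{lemma: enlarging}. Now work from the leaves towards the root. At each node $t$, keep uncountably many successors for which the sets $F(t \cat \gamma)$ form a $\Delta$-system, and let $F(t)$ be its root. The resulting tree $T$ satisfies~(i). Define
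\begin{align*}
  \varphi(x, a) \assign \sup \set{\varphi_s(x, a)}{s \text{ is a leaf of } T \text{ whose entries are at most } a},
\end{align*}
  which is a countable ordinal. By elementarity all these choices can be made so that $T$, $F$ and $\varphi$ belong to $N_m$. Then $F(\emptyset)$ is a finite element of $N_m$, so (ii) holds.

  For (iii), let $a_j$ and $b_j$ be the entries of $\sigma$. By Lemma~\ref{lemma: enlarging},
\begin{align*}
  F(s) \cup \set{x}{\varphi_s(x, a_j) > b_j \text{ for some } j \text{ with } m \leq j < m + r} \in \U(s, q).
\end{align*}
  For $j \geq m$ we have $\varphi \in N_j$, so $\varphi_s(x, a_j) \leq \varphi(x, a_j) < \delta_j(x, a_j)$ by~\eqref{eq: bound}. Hence each point of the second set is caught by $\sigma$.
\end{proof}

  Enumerate the tasks as $(m_n, q_n, r_n)$, where $n$ ranges over an initial segment of~$\omega$, and fix $T_n$ and $F_n$ as in the lemma.

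\subsection{Choosing indices}

  Let $M_0 \in M_1 \in \dots$ be countable elementary submodels of $H(\chi)$ with $\bigcup_j N_j \subseteq M_0$, and let $\theta_i \assign M_i \cap \omega_1$. From now on, $\sigma$ is the index of length $\omega$ with entries
\begin{align*}
  & a_j \assign \theta_{4j}, & & e_j \assign \theta_{4j+2}, & & b_j \assign \theta_{4j+3},
\end{align*}
  and $\sigma_m$ consists of its first $m$ triples.

\begin{lemma} \label{lemma: generic}
  If $\sigma_m \in S(m, q, r)$, then $(m, q, r)$ is a task.
\end{lemma}

\begin{proof}
  Call a sequence with $3m$ entries good if it lies in $S(m, q, r)$. Call a shorter sequence $t$ good if $t \cat \gamma$ is good for uncountably many $\gamma$. The set of good sequences belongs to $M_0$. Suppose that $t \cat \theta_i$ is a good initial segment of $\sigma_m$. The set of all $\gamma$ such that $t \cat \gamma$ is good belongs to $M_i$ and contains $\theta_i \notin M_i$, so it is uncountable and $t$ is good. By downward induction the empty sequence is good. The sequences all of whose initial segments are good therefore form a tree for $S(m, q, r)$.
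\end{proof}

\begin{lemma} \label{lemma: far}
  Let $B \in M_i$ be an uncountable subset of $\omega_1$, let $G \subseteq \omega_1 \setminus \theta_i$ be finite, and let $k < \omega$. Then uncountably many $\gamma \in B$ satisfy $\rho(u, \gamma) \geq k$ for all $u \in G$.
\end{lemma}

\begin{proof}
  Call a finite set $G' \subseteq \omega_1$ blocking if all but countably many $\gamma \in B$ satisfy $\rho(u, \gamma) < k$ for some $u \in G'$. The family of blocking sets belongs to $M_i$. Suppose that $G$ is blocking. Then there is a blocking set above each $\beta < \theta_i$, and hence by elementarity above each $\beta < \omega_1$. Choose infinitely many pairwise disjoint blocking sets. Some $\gamma \in B$ lies above all of them and is not an exception for any of them. This $\gamma$ contradicts~\eqref{eq: finite}.
\end{proof}

\begin{lemma}[Choosing a leaf for each task] \label{lemma: leaves}
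  There are leaves $s_n \in T_n$, with entries $a^n_j$, $e^n_j$, $b^n_j$, such that:
\begin{enumerate}[(i)]
  \item $\theta_{4j} < a^n_j < \theta_{4j+1} < e^n_j < \theta_{4j+2} < b^n_j < \theta_{4j+3}$ for each $j < m_n$,
  \item $s_n$ is apart from $\sigma_{m_n}$ and from each $s_l$ with $l < n$,
  \item the sets $F_n(s_n) \setminus F_n(\emptyset)$ are pairwise disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
  Suppose that $s_l$ has been chosen for $l < n$, and let $k \assign \max_{l \leq n} m_l$. We choose the entries of $s_n$ one at a time. Let $t \in T_n$ be the part chosen so far. According to~(i), the next entry must lie in an interval $(\theta_i, \theta_{i+1})$, and the entries of $t$ lie below $\theta_i$. The uncountable set $B \assign \set{\gamma}{t \cat \gamma \in T_n}$ thus belongs to $M_i$.

  Let $G$ be the finite set of entries of the $s_l$ for $l < n$ which lie in $(\theta_i, \theta_{i+1})$. By Lemma~\ref{lemma: far}, the set
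\begin{align*}
  \set{\gamma \in B}{\gamma > \theta_i \text{ and } \rho(u, \gamma) \geq k \text{ for all } u \in G}
\end{align*}
  is uncountable. It belongs to $M_{i+1}$, so it has infinitely many elements below $\theta_{i+1}$. By~\eqref{eq: finite}, only finitely many of these satisfy $\rho(\gamma, \theta_{i+1}) < k$. By Lemma~\ref{lemma: tasks}(i), only finitely many are such that $F_n(t \cat \gamma) \setminus F_n(t)$ meets the finite set $\bigcup_{l < n} F_l(s_l)$. Take any other one as the next entry.

  This secures (i) and (iii). The order relations required by (ii) follow from (i). The inequalities for $\rho$ were secured when choosing $b^n_j$, because at that step $\theta_{i+1} = b_j$ and $G$ contains each $b^l_j$ with $l < n$ and $j < m_l$.
\end{proof}

\subsection{Finding two windows}

\begin{proof}[Proof of Theorem~\ref{thm: windows}]
  By Lemmas~\ref{lemma: apart} and~\ref{lemma: leaves}, the sets $V(s_n)$ are pairwise disjoint, and so are the sets $F_n(s_n) \setminus F_n(\emptyset)$. Each point is therefore subject to at most two of the requirements in the first line below, and there is $\ell\colon X \to \omega$ such that
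\begin{align}
  & x \in V(s_n) \cup (F_n(s_n) \setminus F_n(\emptyset)) \implies \ell(x) \geq m_n, \label{eq: late} \\
  & x \in E \implies x \in E_{\ell(x)}. \label{eq: base}
\end{align}
  For each $f\colon X \to \omega$ define $f^{*}\colon X \to \omega$ by
\begin{align*}
  f^{*}(x) \assign
  \begin{cases}
    h_\sigma(x) & \text{if } x \in D(\sigma), \\
    \max \{ f(x), \ell(x) \} & \text{otherwise.}
  \end{cases}
\end{align*}
  If $m = m(f^{*})$, then by~\eqref{eq: initial}
\begin{align}
  W(f^{*}) = V(\sigma_m) \cup \set{x \notin D(\sigma)}{f(x) < m \text{ and } \ell(x) < m}. \label{eq: window}
\end{align}
  Say that $f$ \emph{realizes} $(m, q)$ if $m = m(f^{*})$ and $q\colon E_m \to 2$ agrees with $p_{f^{*}}$ on $E_m \cap W(f^{*})$. In that case $f^{*}$ witnesses that $\set{x}{f(x) < m} \in \U(\sigma_m, q)$.

  Each $f$ realizes some pair. The $\aleph_0$-filter generated by the countably many upsets $\U(\sigma_m, q)$, where $(m, q)$ ranges over the realized pairs, is therefore tight. As $X$ is thin, it contains a finite set. By Lemma~\ref{lemma: generating}, there are a pair $(m, q)$, realized by some $f$, and a number $r$ such that $\sigma_m \in S(m, q, r)$. By Lemma~\ref{lemma: generic}, $(m, q, r)$ is a task, say $(m_n, q_n, r_n)$. By Lemmas~\ref{lemma: tasks}(iii) and~\ref{lemma: leaves}(i),
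\begin{align*}
  A \assign F_n(s_n) \cup D(\sigma) \in \U(s_n, q).
\end{align*}
  Let $g$ witness this as in~\eqref{eq: witness}, so that $m(g) = m$ and $W(g) \subseteq V(s_n) \cup (A \setminus D(s_n))$.

  We claim that $W(f^{*}) \cap W(g) \subseteq E_m$. Let $x$ lie in this intersection. If $x \in V(\sigma_m)$, then Lemma~\ref{lemma: apart} gives both $x \in D(s_n)$ and $x \notin V(s_n)$, contradicting $x \in W(g)$. Hence $x \notin D(\sigma)$ and $\ell(x) < m$ by~\eqref{eq: window}. By~\eqref{eq: late}, $x$ lies neither in $V(s_n)$ nor in $F_n(s_n) \setminus F_n(\emptyset)$. Since $x \in W(g)$, this leaves only $x \in F_n(\emptyset) \subseteq E$. Then $x \in E_m$ by~\eqref{eq: base}, as claimed.

  The set $W(f^{*}) \cap W(g)$ is thus finite, and on it both $p_{f^{*}}$ and $p_g$ agree with $q$. The functions $f^{*}$ and $g$ are as required.
\end{proof}

\section{Normal Moore spaces}

  A \emph{Moore space} is a regular $T_1$ space with a \emph{development}, that is, a sequence of open covers $\mathcal{G}_n$ such that for each point $y$ the sets $\bigcup \set{G \in \mathcal{G}_n}{y \in G}$ form a neighbourhood base at $y$. A space is \emph{metacompact} if each open cover has a point-finite open refinement. It is \emph{collectionwise normal} if the members of each discrete family of closed sets can be enlarged to pairwise disjoint open sets. Each metrizable space is collectionwise normal~\cite{bing}.

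\subsection{Defining the space}

  We define sets $\Sigma_n$ and $Z_n$ by recursion on $n$. Let $\Sigma_n$ consist of all sequences
\begin{align*}
  t = \seq{\alpha, A_0, \dots, A_{n-1}}, \text{ where } \alpha < \omega_1 \text{ and } A_i \subseteq Z_0 \cup \dots \cup Z_i,
\end{align*}
  and let $Z_n$ be the set of all functions $\Sigma_n \to 2$. The sets $Z_n$ are pairwise disjoint, and each has size less than $\beth_\omega$. Let $X \assign \bigcup_n Z_n$.

  For $j \leq n$ we write $t|j$ for the initial segment of $t$ which lies in $\Sigma_j$. The sequence $t$ determines a function $\pi_t\colon A_0 \cup \dots \cup A_{n-1} \to 2$ by
\begin{align*}
  \pi_t(z) \assign z(t|j) \text{ for } z \in Z_j.
\end{align*}
  If $u$ extends $t$, then $\pi_u$ extends $\pi_t$.

  Let $Y$ be the set of all infinite sequences $y = \seq{\alpha, A_0, A_1, \dots}$ such that $y|n \in \Sigma_n$ for each $n$ and $\bigcup_i A_i = X$. Let $I$ be the set of all pairs $\{ u, v \}$ such that $u$ and $v$ lie in the same $\Sigma_n$, their first entries differ, and $\pi_u$ and $\pi_v$ agree on their common domain. For $t \in \bigcup_n \Sigma_n$ let
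\begin{align*}
  B(t) \assign \set{y \in Y}{y \text{ extends } t} \cup \set{\{ u, v \} \in I}{u \text{ or } v \text{ extends } t}.
\end{align*}
  The space $\mathbb{M}$ has the underlying set $Y \cup I$. The points of $I$ are isolated, and the sets $B(y|n)$ form a neighbourhood base at $y \in Y$. Each $B(t)$ is open.

\begin{lemma} \label{lemma: normal}
  $\mathbb{M}$ is normal.
\end{lemma}

\begin{proof}
  For $z \in Z_j$ and $i \in \{ 0, 1 \}$ consider the open set
\begin{align*}
  O_i(z) \assign \bigcup \set{B(t)}{z \in \dom \pi_t \text{ and } \pi_t(z) = i}.
\end{align*}
  It contains each $y \in Y$ with $z(y|j) = i$, because $z \in \dom \pi_{y|n}$ for large $n$. Moreover, $O_0(z)$ and $O_1(z)$ are disjoint. Indeed, if $B(t) \cap B(t')$ contains a point of $Y$, then one of $\pi_t$ and $\pi_{t'}$ extends the other. If it contains $\{ u, v \} \in I$, then both are restrictions of the function $\pi_u \cup \pi_v$.

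  Let $H$ and $K$ be disjoint closed sets. Define $z_j \in Z_j$ by letting $z_j(t) = 1$ if and only if no point of $K \cap Y$ extends $t$. The open sets $U_j \assign O_1(z_j)$ cover $H \cap Y$. Their closures miss $K \cap Y$, since $K \cap Y \subseteq O_0(z_j)$. Symmetrically, $K \cap Y$ is covered by open sets $V_j$ whose closures miss $H \cap Y$. Then
\begin{align*}
  & U \assign \bigcup_j \Big( U_j \setminus \bigcup_{i \leq j} \overline{V_i} \Big), & & V \assign \bigcup_j \Big( V_j \setminus \bigcup_{i \leq j} \overline{U_i} \Big)
\end{align*}
  are disjoint open sets which include $H \cap Y$ and $K \cap Y$, respectively. Since the points of $I$ are isolated, $(U \setminus K) \cup H$ and $(V \setminus H) \cup K$ are disjoint open sets which include $H$ and $K$.
\end{proof}

\begin{lemma} \label{lemma: moore}
  $\mathbb{M}$ is a metacompact Moore space.
\end{lemma}

\begin{proof}
  Let $\mathcal{G}_n$ consist of the sets $B(t)$ for $t \in \Sigma_n$ and the singletons of points of $I$. The only member of $\mathcal{G}_n$ which contains $y \in Y$ is $B(y|n)$. For large $n$, the only member which contains a given point of $I$ is its singleton. The covers $\mathcal{G}_n$ thus form a development. They also show that $\mathbb{M}$ is $T_1$, so it is regular by Lemma~\ref{lemma: normal}.

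  Given an open cover, consider the minimal sequences $t$ such that $B(t)$ is included in some member of the cover. The corresponding sets $B(t)$ cover $Y$, and each point lies in at most two of them. Adding the singletons of the remaining points yields a point-finite open refinement.
\end{proof}

\subsection{Failure of collectionwise normality}

  For $\alpha < \omega_1$ let $Y_\alpha$ be the set of points of $Y$ with first entry $\alpha$. The open set $B(\seq{\alpha})$ includes $Y_\alpha$ and meets no other $Y_\beta$, and the points outside $Y$ are isolated. The sets $Y_\alpha$ therefore form a discrete family of closed sets.

\begin{lemma} \label{lemma: not separated}
  If $X$ is thin, then the sets $Y_\alpha$ cannot be enlarged to pairwise disjoint open sets.
\end{lemma}

\begin{proof}
  Let $G_\alpha \supseteq Y_\alpha$ be open sets. For $f\colon X \to \omega$ and $\alpha < \omega_1$ define $y_{\alpha, f} \in Y_\alpha$ by
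\begin{align*}
  y_{\alpha, f} \assign \seq{\alpha, A_0, A_1, \dots}, \text{ where } A_i \assign \set{z \in Z_0 \cup \dots \cup Z_i}{f(z) \leq i}.
\end{align*}
  For each $f$ there are a number $m(f)$ and an uncountable set $J_f \subseteq \omega_1$ such that
\begin{align*}
  B(t_{\alpha, f}) \subseteq G_\alpha \text{ for each } \alpha \in J_f, \text{ where } t_{\alpha, f} \assign y_{\alpha, f}|m(f).
\end{align*}
  The domain of $\pi_{t_{\alpha, f}}$ does not depend on $\alpha$, and it is included in the window $W(f) = \set{z}{f(z) < m(f)}$. On this domain let $p_f$ be the pointwise limit of the functions $\pi_{t_{\alpha, f}}$ along a non-principal ultrafilter on $J_f$. Let $p_f$ be $0$ on the rest of $W(f)$. For each finite $L \subseteq X$ there are then infinitely many $\alpha \in J_f$ such that $\pi_{t_{\alpha, f}}$ agrees with $p_f$ at all points of $L$ where it is defined.

  Theorem~\ref{thm: windows} gives $f$ and $g$ such that $m(f) = m(g)$, the set $L \assign W(f) \cap W(g)$ is finite, and $p_f$ and $p_g$ agree on $L$. Choose distinct $\alpha \in J_f$ and $\beta \in J_g$ as above for this $L$, and let $u \assign t_{\alpha, f}$ and $v \assign t_{\beta, g}$. Both lie in $\Sigma_{m(f)}$. The common domain of $\pi_u$ and $\pi_v$ is included in $L$, so they agree on it. Therefore $\{ u, v \}$ is a point of $I$, and it lies in $B(u) \cap B(v) \subseteq G_\alpha \cap G_\beta$.
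\end{proof}

\begin{theorem}[Normal Moore spaces] \label{thm: main}
  Suppose that no weakly Mahlo cardinal is less than or equal to $2^{\aleph_0}$, or more generally that $\cont$ is thin. Then $\mathbb{M}$ is a normal metacompact Moore space which is not collectionwise normal, and hence not metrizable.
\end{theorem}

\begin{proof}
  Since $|X| \leq \beth_\omega$, the set $X$ is thin by Corollary~\ref{cor: beth}. Now apply Lemmas~\ref{lemma: normal}, \ref{lemma: moore} and~\ref{lemma: not separated}.
\end{proof}

\begin{corollary}
  If $2^{\aleph_0} = \aleph_2$, then there is a normal Moore space which is not metrizable.
\end{corollary}

\begin{corollary}
  Each of the following implies that there is a weakly Mahlo cardinal $\nu \leq 2^{\aleph_0}$:
\begin{enumerate}[(i)]
  \item every normal Moore space is metrizable,
  \item every normal metacompact Moore space is metrizable,
  \item in every normal first countable $T_1$ space, each discrete family of $\aleph_1$ closed sets can be enlarged to a family of pairwise disjoint open sets.
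\end{enumerate}
\end{corollary}

  What the proof extracts from each of these statements is a tight $\aleph_0$-filter on $\cont$ with no finite member. We do not know whether the existence of such an $\aleph_0$-filter implies that $\cont$ carries a proper $\sigma$-complete $\sigma$-saturated ideal containing all singletons.

\end{document}
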